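\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\W}{\mathcal W}
\newcommand{\U}{\mathcal U}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\RR}{\mathcal R}
\newcommand{\ZZ}{\mathcal Z}
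\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Diff}{Diff}

\begin{document}
\title{Restricted modules over principal $W$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the restricted (smooth) modules over the principal $W$-algebra of any simple Lie algebra at any noncritical level. We determine exactly when a universal Whittaker module of integral slope is irreducible. We construct twisted free field realizations at every such level and prove that they induce equivalences of categories. It follows that every irreducible restricted module is the socle of exactly one standard module, attached to a stratum of irregular types and an irreducible equivariant $D$-module on it. The irreducible modules with regular leading term, and those whose $D$-module has finite support, are classified completely.
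\end{abstract}
\maketitle

\section{Introduction}

The principal $W$-algebra $\W=\W^k(\g)$ of a simple Lie algebra $\g$ is the higher rank counterpart of the Virasoro algebra, which is the case $\g=\mathfrak{sl}_2$. Its highest weight theory is well understood, and the irreducible characters were computed in \cite{A1}. Much less is known about modules on which $L_0$ is not locally finite.

The basic examples are Whittaker modules. For the Virasoro algebra their irreducibility was settled in \cite{OW,LGZ}; see also \cite{FJK}. They are the irregular modules of conformal field theory \cite{GT}, and were introduced in that context for $\g=\mathfrak{sl}_3$ in \cite{KMST}. Recently, Whittaker modules over $\W^k(\mathfrak{sl}_3)$ were studied in \cite{AY} through its embeddings into a Heisenberg algebra and into the product of a Virasoro and a Heisenberg algebra.

Highest weight modules and Whittaker modules are restricted, that is, they are weak modules over the vertex algebra. For the Virasoro algebra, every irreducible restricted module is a highest weight module or is induced from a module over a finite dimensional solvable subquotient \cite{MZ}. Similar theorems hold for several related Lie algebras; see \cite{TYZ} and the references in \cite{XCT}. The restricted $\W$-modules are the category that occurs in local geometric Langlands theory \cite{R}, but to our knowledge its irreducible objects have not been described in any rank greater than one.

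In \cite{XCT}, Whittaker modules over the gap-$p$ Virasoro algebra are analysed through a free field realization on its Heisenberg ideal. This ideal is the Heisenberg algebra of $\mathfrak{sl}_p$ twisted by a Coxeter element. At the self-dual level such twisted Heisenberg modules restrict to $\W$-modules \cite{BBCCN}. At other levels they do not, because the Miura image of $\W$ is not fixed by the Weyl group. We restore this symmetry after a localization, and show that the resulting realizations account for all irreducible restricted modules.

We obtain three main results, valid for all $\g$ and all noncritical $k$.

First, a Whittaker function of integral slope $m$ is an $m$-jet $\chi(t)$ of a curve in $\h/W$. The universal Whittaker module is irreducible if and only if $\dot\chi(0)$ lies outside the tangent cone of the discriminant at $\chi(0)$, with a shift of $\dot\chi(0)$ when $m=1$ (Theorem \ref{thm:whit}). For $\mathfrak{sl}_2$ this is \cite[Theorem 7]{LGZ}.

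Second, the modules whose leading term lies in a given stratum of $\h/W$ form a category equivalent to a category of equivariant twisted modules over the $W$-algebra of a Levi subalgebra (Theorem \ref{thm:equiv}).

Third, iterating this equivalence attaches to every irreducible restricted module a stratum $B$ of irregular types and an irreducible module $E$ over an algebra $(\Diff(B)\otimes\ZZ)\rtimes\Gamma$, where $\ZZ$ is a polynomial ring and $\Gamma$ is finite. The module is recovered from these data as the socle of a twisted free field module (Theorem \ref{thm:main}). This is a quantum form of the Levelt--Turrittin classification of formal connections \cite{BV}.

Not every $E$ occurs, even for $\mathfrak{sl}_2$. We show that all $E$ with finite support occur, and for regular leading terms we give an exact bijection which extends \cite{MZ} (Theorem \ref{thm:reg}). For the remaining $E$ we do not give a criterion for the socle to be nonzero.

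Several ideas come from other settings. Our notion of depth imitates \cite{MP}, and the strata are the root valuation strata of \cite{GKM}. Universal modules of integral depth appear in \cite{R}. Completion along a stratum is modelled on \cite{BE,Lo}, and localization of vertex algebras on \cite{AKM}. The hidden Weyl symmetry is an asymptotic form of the reflection operators of \cite{MO}.

Section 2 sets up a filtration on modes. Section 3 treats Whittaker modules and modules with regular leading term. Section 4 contains the twisted free field realizations and the equivalence, and Section 5 the description of all irreducible restricted modules. The appendix constructs the vertex algebra homomorphism used in Section 4.

Vector spaces are over $\C$ unless stated otherwise. We write $\h,\Phi,\Pi,W$ for a Cartan subalgebra, the roots, the simple roots and the Weyl group of $\g$, and identify $\h$ with $\h^*$. We fix $k$ with $\kappa=k+h^\vee\ne0$. Schur's lemma for irreducible modules of countable dimension is used freely.

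\section{Preliminaries}

\subsection{Principal $W$-algebras}
For a nondegenerate subspace $\fa\subset\h$, let $\pi_\fa$ be the Heisenberg vertex algebra with $b(z)b'(z')\sim\kappa(b,b')(z-z')^{-2}$. As a vector space it is a polynomial ring in variables $\partial^nb$, which have \textbf{weight} $n+1$ and \textbf{degree} $1$. Let $F_p$ be the span of the monomials of degree at most $p$. By Wick's theorem,
\begin{equation}\label{eq:wick}
(F_p)_{(l)}F_{p'}\subset F_{p+p'}\quad(l\in\Z),\qquad (F_p)_{(l)}F_{p'}\subset F_{p+p'-2}\quad(l\ge0).
\end{equation}
Subalgebras carry the induced filtration. The \textbf{symbol} of $a\in F_p$ is its component of degree $p$.

For $I\subset\Pi$, let $\Phi_I$, $W_I$ and $\h_I$ be the root system, the Weyl group and the span of $I$. Put
\[\fc_I=\h_I/W_I,\qquad N_I=\{u\in W\mid uI=I\}.\]
The stabilizer of $\Phi_I$ in $W$ is $W_I\rtimes N_I$. Let $\W_I\subset\pi_{\h_I}$ be the Miura image of the principal $W$-algebra of the semisimple Lie algebra with simple roots $I$. The Miura map is injective, so $\W_\Pi=\W$.

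\begin{proposition}[\cite{FF,FB,A2,ACL,G}]\label{prop:W}
{\rm(1)} $\W_I$ is freely generated by elements $x^i$ of weights $d_i$, whose components of degree $d_i$ are basic invariants $P_i$ of $W_I$.

{\rm(2)} If $I\subset J$, then $\W_J\subset\W_I\otimes\pi_\fa$, where $\fa=\h_J\cap\h_I^\perp$.

{\rm(3)} The group $N_I$ preserves $\W_I$ and fixes its conformal vector.
\end{proposition}

For generic $\kappa$, (2) and (3) hold because $\W_I$ is the joint kernel of the screening operators indexed by $I$. They persist for all $\kappa\ne0$ because the weight spaces of $\W_I$ form subbundles over the $\kappa$-line. We choose the span of the $x^i$ to be $N_I$-stable.

In the rest of this section, $V=\W_I\otimes\pi_\fa$ with $\fa\perp\h_I$, and $\theta\in N_I$ preserves $\fa$. We add a basis of $\fa$ to the generators $x^i$, and take all of them to be eigenvectors of $\theta$. Their symbols $P_i$ are coordinates on $\fc=\fc_I\times\fa$, and $\gr V=\C[\partial^nP_i]$. The Jacobian of $P:\h_I\oplus\fa\to\fc$ is a multiple of the product of the positive roots in $\Phi_I$. In particular, $P$ is \'etale at the $\theta$-fixed point $\rho_I$, the half sum of these roots.

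\subsection{Restricted modules}
\begin{definition}
A \textbf{restricted} $\theta$-twisted $V$-module is a weak $\theta$-twisted module. Thus an element $a$ with $\theta a=e^{2\pi im}a$ has modes $a_{(m)}$, each vector is killed by $a_{(m)}$ for $m\gg0$, $\mathbf 1_{(m)}=\delta_{m,-1}$, and for $l\in\Z$
\begin{equation}\label{eq:B}
\sum_{j\ge0}\tbinom mj(a_{(l+j)}a')_{(m+n-j)}=\sum_{j\ge0}(-1)^j\tbinom lj\big(a_{(m+l-j)}a'_{(n+j)}-(-1)^la'_{(n+l-j)}a_{(m+j)}\big).
\end{equation}
\end{definition}

Write $a_n=a_{(n+\wt a-1)}$, and let $\U$ be the algebra generated by these operators on all restricted modules. Fix a rational number $r\ge0$. For a homogeneous $a\in F_pV$, put
\[a_{[s]}=a_{rp-s},\]
and call $s$ the \textbf{$r$-degree} of this mode. For $a=x^i$ we take $p=d_i$. A mode whose index is not allowed is zero. Let $F_s\U$ be spanned by the products of modes of total $r$-degree at most $s$. By \eqref{eq:wick} and \eqref{eq:B},
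\begin{equation}\label{eq:comm}
[F_s\U,F_{s'}\U]\subset F_{s+s'-2r}\U .
\end{equation}
A \textbf{monomial} is a product of modes of the generators.

\begin{lemma}\label{lem:str}
Fix a total order on the modes of the generators. For any vector $v$ in a restricted module, $F_s\U v$ is spanned by the ordered monomials of $r$-degree at most $s$ applied to $v$.
\end{lemma}
\begin{proof}
Apply to $v$ a product of modes of elements $a^j\in F_{p_j}V$, and use induction on $\sum p_j$. We may interchange two adjacent factors. We may also replace a factor by the normally ordered sum of monomials prescribed by its symbol, which is finite on any vector. By \eqref{eq:wick} and \eqref{eq:B} with $l=0,-1$, each operation only introduces products with the same total index and smaller $\sum p_j$.
\end{proof}

For a restricted module $M$ and $K\ge0$, put $M^K=\{v\mid F_{<-K}\U v=0\}$. By the lemma, $M^0$ equals
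\[\Omega_r(M)=\{v\in M\mid x^i_nv=0\text{ whenever }n>rd_i\}.\]
If $M\neq0$, there is a least $r\ge0$ with $\Omega_r(M)\ne0$, since the numbers $n/d_i$ form a discrete set. We call it the \textbf{depth} of $M$.

Let $r>0$ and $v\in M^K$. Then $\gr(\U v)$ is a quotient ring of $S=\C[x^i_{[s]}]$ with no components of degree below $-K$. The proof of Lemma \ref{lem:str} gives the following \textbf{symbol rule}: the modes of $a\in F_pV$ act on $\gr(\U v)$ as the coefficients of the symbol of $a$ evaluated on the series
\begin{equation}\label{eq:symb}
P_i=\sum_sx^i_{[s]}z^{s-(r+1)d_i}.
\end{equation}

Let $Q_{r,K}$ be the universal restricted module generated by a vector $v$ with $F_{<-K}\U v=0$.

\begin{lemma}\label{lem:pbw}
Let $r\geq 0$, and order the modes so that those of negative $r$-degree stand on the right. The ordered monomials whose negative factors have total $r$-degree at least $-K$ give a basis of $Q_{r,K}$.
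\end{lemma}
\begin{proof}
First let $r=m$ be a positive integer and $K=0$. The monomials span by Lemma \ref{lem:str}. Map $Q_{m,0}$ to the corresponding induced module of the twisted Heisenberg algebra of $\h_I\oplus\fa$. By the symbol rule, the map on associated graded spaces is the pull-back along $b(t)\mapsto P(b(t))$, a map between spaces of $\theta$-twisted arcs. Since $P$ is equivariant and \'etale at a fixed point, every twisted arc in $\fc$ starting in a dense open subset of $\fc^\theta$ lifts. So the pull-back is injective, and the monomials are independent.

In general, choose an integer $m>r$ such that $x^i_n$ has $r$-degree below $-K$ whenever $n>md_i$. Then $Q_{r,K}=Q_{m,0}/\U F_{<-K}\U v$. We claim that this submodule is spanned by the basis monomials whose negative factors have total $r$-degree below $-K$.

Consider $uu'v$, where $u,u'$ are products of modes and $u'$ has $r$-degree below $-K$. Straighten $u'$ and transfer its nonnegative factors to $u$. Then straighten $u$, transfer its negative factors to $u'$, and straighten $u'$ again. The main terms are as claimed. All other terms have the form $uu'v$ with smaller $\sum p_j$, so the claim follows by induction.
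\end{proof}

\subsection{Supports and localization}
For $r>0$, let $\CC_r$ be the category of restricted modules with $M=\bigcup_KM^K$. This union is always a submodule, so an irreducible module of depth $r$ lies in $\CC_r$. Every nonzero $M\in\CC_r$ has $\Omega_r(M)\ne0$. The \textbf{top modes} $x^i_{[0]}$ are coordinates on
\[\fc^r=\{c\in\fc\mid\theta c=e^{-2\pi ir}\cdot c\},\]
where $\C^\times$ acts on $\fc$ by scaling. Let $\Supp M\subset\fc^r$ be the zero set of the polynomials in the top modes that are nilpotent in every $\gr(\U v)$.

\begin{lemma}\label{lem:loc}
Let $M\in\CC_r$ and $D\in F_0\U$.

{\rm(1)} The generalized eigenspaces of $D$ are submodules. The operator $D$ is locally nilpotent on $\U v$ if and only if its symbol in $\gr(\U v)$ is nilpotent.

{\rm(2)} The space $M[D^{-1}]=\C[D^{\pm1}]\otimes_{\C[D]}M$ is naturally a module in $\CC_r$. If $D$ is invertible on $M$, then $D^{-1}$ preserves each $M^K$.

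{\rm(3)} Choose $0<r'<r$ so that no $x^i$ has a mode with index strictly between $r'd_i$ and $rd_i$. Then $\CC_{r'}$ consists of the modules in $\CC_r$ with support contained in $\{0\}$.
\end{lemma}
\begin{proof}
For $u\in\U$, $v\in M^K$ and $N\ge0$ we have
\[uD^Nv=\sum_{j\ge0}\tbinom NjD^{N-j}\big((-\operatorname{ad}D)^ju\big)v .\]
By \eqref{eq:comm}, the number of nonzero terms is bounded independently of $N$. This gives the first part of (1). The second part holds because the filtration of $\U v$ is bounded below.

For $N<0$ we use the same formula to define the action on $M[D^{-1}]$. After multiplication by $D^{-N}$, every identity to be checked on $D^Nv$ is polynomial in $N$, since the sums in \eqref{eq:B} are uniformly finite on $M^K$. It holds for $N\ge0$, hence for all $N$. The formula also shows that $F_{<-K}\U$ kills $D^Nv$. This proves (2).

For (3), the modes of negative $r'$-degree are the modes of nonpositive $r$-degree. Suppose that the top modes are locally nilpotent, and let $v\in M^K$. Each top mode is then nilpotent on $F_0\U v$. An ordered monomial in these modes with very negative $r'$-degree either has $r$-degree below $-K$ or contains a high power of a top mode. So it kills $v$, and $M\in\CC_{r'}$ by Lemma \ref{lem:str}. The converse is clear.
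\end{proof}

When $D$ is invertible, we write $\U^\circ$ for $\U$ with $D^{-1}$ adjoined in degree $0$. Then \eqref{eq:comm} and Lemma \ref{lem:loc}(1) hold for $\U^\circ$.

Let $Z$ be a closed subvariety of an open set $\{f\ne0\}\subset\fc^r$. Let $\fn\subset S[f^{-1}]$ be generated by the ideal of $Z$ and the $x^i_{[s]}$ with $s<0$. Let $\fn_K$ be generated by $\fn^K$ and the $x^i_{[s]}$ with $s<-K$. Denote by $\widehat S_Z$ the degreewise completion of $S[f^{-1}]$ with respect to the ideals $\fn_K$.

\begin{lemma}\label{lem:etale}
Let $\fc',Z'$ be a second set of such data, and let $q:\fc'\to\fc$ be a homogeneous map compatible with the twists and \'etale along $Z'$. Let a finite group $\Gamma_0$ act on $\fc'$ over $\fc$, commuting with scaling and with the twist, so that $Z'\to Z$ is a principal $\Gamma_0$-bundle. Then $x(t)=q(x'(t))$, where $x(t)=(\sum_sx^i_{[s]}t^s)_i$, defines a topological isomorphism $\widehat S_Z\to(\widehat S'_{Z'})^{\Gamma_0}$.
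\end{lemma}
\begin{proof}
A continuous homomorphism from $\widehat S_Z$ to a discrete commutative algebra is a Laurent series $x(t)$ in a root of $t$, equivariant for the monodromy, which modulo a nilpotent ideal is a power series with $x(0)\in Z$. By Hensel's lemma and the infinitesimal lifting property, each lift of $x(0)$ to $Z'$ extends uniquely to a lift of $x(t)$. This lift is equivariant by uniqueness. Hence the map of formal schemes is a principal $\Gamma_0$-bundle.
\end{proof}

\section{Whittaker $\W$-modules}

In this section $\theta=1$ and $r>0$. Put $g^{ij}=(dP_i,dP_j)\in\C[\fc]$. The discriminant $\det(g^{ij})$ is a nonzero multiple of $\prod_{\beta\in\Phi_I}\beta$, and a point where it does not vanish is called \textbf{regular}.

\subsection{Modules with regular leading term}
\begin{lemma}\label{lem:pair}
Modes of $r$-degree at most $2r$ preserve $\Omega_r(M)$. On this space
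\[[x^i_{[s]},x^j_{[2r-s]}]=\kappa(r-s)\,g^{ij}(x_{[0]})\]
whenever the second mode is allowed. In particular, the modes of $r$-degree at most $r$ commute on $\Omega_r(M)$.
\end{lemma}
\begin{proof}
The first assertion follows from \eqref{eq:comm}. In degree $d_i+d_j-2$, the elements $x^i_{(0)}x^j$ and $x^i_{(1)}x^j$ have symbols $\kappa(\partial\,dP_i,dP_j)$ and $\kappa g^{ij}$, and the higher products have symbol $0$. By \eqref{eq:symb} we must evaluate these at $b(z)=\lambda z^{-r-1}$, where $P(\lambda)=x_{[0]}$. With $n=rd_i-s$, \eqref{eq:B} gives
\[\kappa\big(-(r+1)(d_i-1)+n+d_i-1\big)g^{ij}=\kappa(r-s)g^{ij}.\]
If the first mode is not allowed, then $r(d_i+d_j-2)\notin\Z$, and $g^{ij}$ vanishes on $\fc^r$.
\end{proof}

\begin{definition}
A \textbf{Whittaker function of slope $r$} assigns a scalar $\chi(x^i_n)$ to each mode with $r(d_i-1)\le n\le rd_i$, and $0$ to each mode with $n>rd_i$. The \textbf{universal Whittaker module} $M_\chi$ is the universal restricted module generated by a vector on which these modes act by $\chi$. We write $\chi(t)=(\sum_{0\le s\le r}\chi(x^i_{[s]})t^s)_i$.
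\end{definition}

By Lemmas \ref{lem:pbw} and \ref{lem:pair}, $Q_{r,0}$ is a free right module over the polynomial ring in the $x^i_{[s]}$, $0\le s\le r$. Hence $M_\chi$ has a basis of ordered monomials in the modes of $r$-degree greater than $r$.

Similarly, the finitely many modes $x^i_{[s]}$ with $0\le s\le2r$ generate an algebra $H_r$ acting on $Q_{r,0}$ on the right, and on every $\Omega_r(M)$ on the left. By \eqref{eq:comm}, a commutator of two of them is a polynomial in the same modes, of smaller $r$-degree than their product. So their ordered monomials form a basis of $H_r$. Moreover, $Q_{r,0}$ is free over $H_r$ on the ordered monomials in the modes of $r$-degree greater than $2r$. Put $\Ind E=Q_{r,0}\otimes_{H_r}E$. For the Virasoro algebra, $H_r$ is the enveloping algebra of the solvable subquotient with basis $L_n$, $0\le n\le2r$.

\begin{theorem}\label{thm:reg}
{\rm(1)} If $\chi(0)$ is regular, then $M_\chi$ is irreducible.

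{\rm(2)} Let $V=\W$. The functors $\Ind$ and $\Omega_r$ give inverse bijections between the irreducible $H_r$-modules on which $\det g^{ij}(x_{[0]})$ is injective, and the irreducible restricted modules of depth $r$ whose support contains a regular point.
\end{theorem}
\begin{proof}
In case (1), let $M=M_\chi$, let $E$ be spanned by the generator, and put $\varrho=r$. In case (2), let $E$ be any $H_r$-module on which the discriminant is injective, and put $M=\Ind E$, $\varrho=2r$ and $\chi=0$. For the filtration $F_s\U E$ we have $\gr M=\C[x^i_{[s]}\mid s>\varrho]\otimes E$.

Let $u\notin E$ have degree $s_0$ and symbol $\bar u$. Let $s$ be the largest $r$-degree of a variable occurring in $\bar u$. The operator $x^i_{[2r-s]}-\chi(x^i_{[2r-s]})$ kills $E$. Commuting it to the right, we see that it sends $u$ to a vector of degree at most $s_0-s$ with symbol
\[\kappa(s-r)\sum_jg^{ij}(x_{[0]})\,\partial\bar u/\partial x^j_{[s]} .\]
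Indeed, its commutators with the other variables in $\bar u$ have negative $r$-degree and act on $\gr M$ by zero. This symbol is nonzero for some $i$, since the discriminant is injective.

Thus every nonzero submodule meets $E$, which proves (1). In case (2) we also get $\Omega_r(\Ind E)=E$. Since $\Ind$ is exact and faithful, $\Ind E$ is irreducible if and only if $E$ is. Conversely, let $M$ be irreducible as in (2). The discriminant is injective on $\Omega_r(M)$ by Lemma \ref{lem:loc}(1). The kernel of $\Ind\Omega_r(M)\to M$ meets $\Omega_r(M)$ trivially, so this map is an isomorphism.
\end{proof}

\subsection{Structure of universal Whittaker modules}
Let $\chi$ be a Whittaker function on $\W$ of integral slope $m\ge1$. Write $\chi(0)=P(\lambda)$, with $\lambda$ chosen so that the roots vanishing on it form $\Phi_I$ for some $I\subset\Pi$. Put $\fa=\h_I^\perp$ and $V'=\W_I\otimes\pi_\fa$. The map $q:\fc_I\times\fa\to\fc_\Pi$ is \'etale at $(0,\lambda)$.

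Let $\chi'$ be a Whittaker function of slope $m$ on $V'$ with $\chi'(0)=(0,\lambda)$. When a mode of $\W$ is straightened in $V'$, the correction terms have $r$-degree smaller by at least $m$. So the generator of $M_{\chi'}$ is a Whittaker vector for $\W$, with Whittaker function
\begin{equation}\label{eq:lift}
q(\chi'(t))+t^m\xi(\lambda)\pmod{t^{m+1}},
\end{equation}
where $\xi$ is a polynomial map which depends only on the generators. Since $q$ is \'etale, there is a unique $\chi'$ for which \eqref{eq:lift} equals $\chi(t)$. We fix this $\chi'$.

\begin{proposition}\label{prop:levi}
The natural map $M_\chi\to M_{\chi'}$ is an isomorphism of $\W$-modules, and every $\W$-submodule of $M_{\chi'}$ is a $V'$-submodule.
\end{proposition}
\begin{proof}
The ring $\gr M_\chi$ is the ring of functions on the arcs congruent to $\chi(0)$ modulo $t^{m+1}$, and similarly for $\chi'$. The map $q$ identifies these two spaces of arcs, which proves the first assertion.

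By Lemma \ref{lem:loc}(1), $M_{\chi'}$ is supported at $(0,\lambda)$. Apply Lemma \ref{lem:etale} to this point, with $\Gamma_0=1$. It shows that $S\to\gr(\U'u)$ is onto for every vector $u$, where $\U'$ is the mode algebra of $V'$. Hence $\U u=\U'u$.
\end{proof}

\begin{lemma}\label{lem:nil}
Suppose that $\chi(0)=0$. Let $h$ be the Coxeter number and $y$ the generator of weight $h$. Then $M_\chi$ is irreducible if and only if $\chi(y_{mh-1})\ne0$.
\end{lemma}
\begin{proof}
All the other generators have weight less than $h$. Put $r=m-1/h$. For an integer $n$, we have $n\ge r(d_i-1)$ if and only if $n\ge m(d_i-1)$, and $n>rd_i$ if and only if $n\ge md_i$. So $M_\chi$ is also a universal Whittaker module of slope $r$, with leading term $(0,\dots,0,\chi(y_{mh-1}))$. If this point is nonzero, it is the image of a regular eigenvector of a Coxeter element \cite{K}. Then Theorem \ref{thm:reg}(1) applies.

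Suppose that $\chi(y_{mh-1})=0$. Then the generator $v$ lies in $\Omega_r(M_\chi)$ for $r=m-1/(h-1)$. The mode $y_{m(h-1)-1}$ has $r$-degree $r$, and all modes on which $\chi$ is defined have $r$-degree at most $r$. By Lemma \ref{lem:pair}, $y_{m(h-1)-1}v$ is a second Whittaker vector of type $\chi$. This is also clear when $r=0$, in which case $\chi=0$. So $M_\chi$ has a non-scalar endomorphism and is reducible.
\end{proof}

\begin{theorem}\label{thm:whit}
Let $\chi$ be a Whittaker function on $\W$ of integral slope $m\ge1$. With $\lambda,I,\chi'$ as above, the following are equivalent.

{\rm(1)} $M_\chi$ is irreducible.

{\rm(2)} For every connected component of $I$, with Coxeter number $h$ and generator $y$ of weight $h$, one has $\chi'(y_{mh-1})\ne0$.

{\rm(3)} The vector $\dot\chi(0)-\delta_{m,1}\xi(\lambda)$ lies outside the tangent cone of the discriminant at $\chi(0)$. (The cone is empty when $\chi(0)$ is regular.)
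\end{theorem}
\begin{proof}
The module $M_{\chi'}$ is the tensor product of the universal Whittaker modules for $\pi_\fa$ and for the components of $I$. The first factor is irreducible by Theorem \ref{thm:reg}(1). So (1) is equivalent to (2) by Proposition \ref{prop:levi} and Lemma \ref{lem:nil}.

Near $(0,\lambda)$, the pull-back of the discriminant is a unit times the product of the discriminants of the components. For a component of rank $\ell$, the discriminant has weighted degree $\ell h$ and does not vanish at $(0,\dots,0,1)$. Its term of lowest order is therefore a nonzero multiple of the $\ell$-th power of the coordinate of degree $h$. Now \eqref{eq:lift} shows that (2) is equivalent to (3).
\end{proof}

\begin{remark}
For $\g=\mathfrak{sl}_p$ and $m\ge2$, view $\chi(t)$ as a characteristic polynomial depending on $t$. Then $M_\chi$ is irreducible if and only if its spectral curve is smooth over $t=0$.
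\end{remark}

\section{Twisted free field realizations}

In this section we fix $J\subset\Pi$, $\theta\in N_J$ and a rational $r>0$, and put $\zeta=e^{-2\pi ir}$. We study $\theta$-twisted $\W_J$-modules in $\CC_r$. This generality is needed for the induction in Section 5.

\subsection{Strata}\label{ss:strata}
Every nonzero point of $\fc_J^r$ is the image of some $\lambda\in\h_J$ such that the roots of $\Phi_J$ vanishing on $\lambda$ form $\Phi_I$, with $I\subsetneq J$. The stabilizer of $\lambda$ in $W_J$ is $W_I$. Hence there is a unique $w\in W_J\theta$ with $w\lambda=\zeta\lambda$ and $wI=I$. Put
\begin{gather*}
\fa=\h_J\cap\h_I^\perp,\qquad \delta=\prod_{\beta\in\Phi_J\setminus\Phi_I}\beta|_\fa,\qquad e=\deg\delta,\\
Z'=\{\mu\in\fa\mid w\mu=\zeta\mu,\ \delta(\mu)\ne0\},\qquad
\Gamma_0=\{u\in W_J\cap N_I\mid uw=wu\}.
\end{gather*}
Since $\delta$ is $w$-invariant, $re\in\Z$. The map $q:\fc_I\times\fa\to\fc_J$ is \'etale along $Z'=\{0\}\times Z'$. We call $Z=q(Z')$ a \textbf{stratum}. The strata partition $\fc_J^r\setminus\{0\}$, and they correspond to the $W_J$-conjugacy classes of the pairs $(\Phi_I,W_Iw)$.

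Let $f_j$ be the $j$-th elementary symmetric function of the roots in $\Phi_J$. Then $f_e|_\fa=\delta$. The strata with a given $e$ are disjoint closed subsets of $\{f_e\ne0\}$, and their union is defined by $f_j=0$ for $j>e$. By the uniqueness of $w$, the fibres of $Z'\to Z$ are free $\Gamma_0$-orbits. So $Z'/\Gamma_0\to\{f_e\neq0\}$ is finite, injective and unramified, and hence $Z'/\Gamma_0\cong Z$. Thus Lemma \ref{lem:etale} applies.

Choose an $N_J$-invariant element of $\W_J$ of weight $j$ with symbol $f_j$, and let $D_j$ be its mode of $r$-degree $0$. Let $\CC_Z$ be the category of $\theta$-twisted $\W_J$-modules in $\CC_r$ which are supported in $\overline Z$ and on which $D=D_e$ is invertible.

Put $V'=\W_I\otimes\pi_\fa$. On a $w$-twisted $V'$-module, let $D'=\delta(b_r)$ be the value of $\delta$ on the commuting top modes of $\pi_\fa$. Let $\CC'$ be the category of $w$-twisted $V'$-modules in $\CC_r$ on which $D'$ is invertible and the top modes of $\W_I$ are locally nilpotent.

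\subsection{The realization}
Invert $\delta$ in the polynomial ring $\pi_\fa$, and call the degree in this ring the $\fa$-degree. Let $\B$ be the graded space whose elements of weight $n$ are the formal sums of elements of weight $n$ in $\W_I\otimes\pi_\fa[\delta^{-1}]$ with $\fa$-degrees tending to $-\infty$. Wick's formula extends all the products $a_{(l)}a'$ to $\B$. The filtration $F$ extends to $\B$, satisfies \eqref{eq:wick}, and is complete in each weight.

The finite group $\Lambda=(W_J\rtimes N_J)\cap N_I$ acts on $\B$ through its action on $\h_J$, and on $\W_J$ through its projection to $N_J$. The inclusion $\W_J\subset\B$ is in general not equivariant. The following correction is constructed in the appendix.

\begin{proposition}\label{prop:phi}
There is a $\Lambda$-equivariant linear map $\varphi:\W_J\to\B$ which preserves the weight, the vacuum and all products, and satisfies $\varphi(a)-a\in F_{p-1}\B$ for $a\in F_p\W_J$.
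\end{proposition}

\begin{proposition}\label{prop:real}
The action of $V'$ on any $M\in\CC'$ extends naturally to an action of $\B$ satisfying \eqref{eq:B}. Through $\varphi$, it makes $M$ an object of $\CC_Z$. On each vector, $\varphi(x^i)_{[s]}$ agrees with an element of $F_s\U'^\circ$ whose symbol is the coefficient of $t^s$ in $q_i(x'(t))$.
\end{proposition}
\begin{proof}
For $f\in\pi_\fa$ the twisted vertex operator is
\begin{equation}\label{eq:flm}
Y(f,z)={:}\,(e^{\Theta_z}f)\big(b(z),\partial b(z),\dots\big)\,{:}\,,
\end{equation}
where the modes $b_n$, $n\ge0$, are placed on the right, and $\Theta_z$ is a second order operator with coefficients in $\C[z^{-1}]$ which lowers the degree by $2$; see \cite[Chapter 9]{FLM}.

We use \eqref{eq:flm} also for $f\in\pi_\fa[\delta^{-1}]$, expanding it as a Taylor series in all the modes $b_n$ with $n\ne r$. If $f$ has degree $j$, then $f_n$ becomes a sum of products of modes and powers of $D'^{-1}$, of $r$-degree at most $rj-n$. On $M^K$ the negative factors have total $r$-degree at least $-K$, so only finitely many terms survive.

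Take $r'<r$ as in Lemma \ref{lem:loc}(3) for $\W_I$. For each $v\in M$ there is a $K$ such that
\[(a\otimes f)_nv=0\quad\text{if }a\in F_p\W_I,\ \deg f=j,\ n>r'p+rj+K .\]
In a fixed weight we may assume that $p+j$ is bounded above, so $r'p+rj\to-\infty$ as $j\to-\infty$. Hence the action extends to $\B$ by continuity. The same estimate shows that both sides of \eqref{eq:B} are finite on $v$ and separately continuous in $a$ and $a'$.

It therefore suffices to check \eqref{eq:B} for $\delta^Na$ and $\delta^{N'}a'$, where $a,a'\in V'$ and $N,N'\in\Z$. By the Taylor expansion, the operator
\[D'^{-N}(\delta^Na)_{(m+Ne(r+1))}\]
agrees on $M^K$ with a polynomial in $N$ with coefficients in $\U'^\circ$, and its $r$-degree does not depend on $N$. Conjugation by $D'^N$ is polynomial in $N$, since $\operatorname{ad}D'$ is locally nilpotent on the algebra generated by the Heisenberg modes. Finally, each homogeneous component of $\delta^{-N-N'}\big((\delta^Na)_{(l)}(\delta^{N'}a')\big)$ is polynomial in $N,N'$.

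Now shift $m$ and $n$ in \eqref{eq:B} by $Ne(r+1)$ and $N'e(r+1)$, apply both sides to $v$, and multiply by $D'^{-N-N'}$. Both sides become polynomial in $N,N'$. They agree for $N,N'\ge0$, hence always.

The element $w\in\Lambda$ acts on $\W_J$ as $\theta$. So $M$ is a restricted $\theta$-twisted $\W_J$-module. The assertion about symbols follows from Proposition \ref{prop:phi} and the symbol rule. In particular $M\in\CC_r$, and $x_{[0]}=q(x'_{[0]})$ modulo nilpotents in each $\gr(\U'^\circ v)$. So the functions vanishing on $Z$ have nilpotent symbols, and $D$ has an invertible symbol. Thus $M\in\CC_Z$.
\end{proof}

\subsection{An equivalence of categories}
The group $\Gamma_0$ fixes $\varphi(\W_J)$ pointwise. The aim of this subsection is the following result.

\begin{theorem}\label{thm:equiv}
The functor $M\mapsto M^{\Gamma_0}$ is an equivalence from the category of $\Gamma_0$-equivariant objects of $\CC'$ to $\CC_Z$.
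\end{theorem}

Let $F_s\A$ be the space of linear operators, defined naturally on all objects of $\CC_Z$, which agree on each vector with some element of $F_s\U^\circ$. Give it the topology of pointwise convergence, and put $\A=\bigcup_sF_s\A$. Define $\A'$ from $\CC'$ in the same way.

There is a cofinal sequence of universal cyclic modules $\U^\circ v_K$ in $\CC_Z$. It is obtained by requiring that $v_K$ be killed by $F_{<-K}\U$ and by the $K$-th powers of lifts of generators of the ideal of $\overline Z$. We have $F_s\A=\varprojlim F_s\U^\circ v_K$, with surjective transition maps. Hence the filtration of $\A$ is complete, and $\gr_s\A=\varprojlim\gr_s(\U^\circ v_K)$ as a topological space.

The objects of $\CC_Z$ are exactly the $\A$-modules for which all the maps $F_s\A\to M$, $a\mapsto av$, are continuous, $M$ being discrete. Indeed, each defining condition of $\CC_Z$, including \eqref{eq:B}, expresses convergence to zero inside some $F_s\A$. The same remarks apply to $\A'$.

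\begin{lemma}\label{lem:iso}
The map $\varphi$ induces an isomorphism $\A\to\A'^{\Gamma_0}$ which is a homeomorphism on each $F_s$.
\end{lemma}
\begin{proof}
For every vector $v$ in an object of $\CC'$, the kernel of $S'[\delta^{-1}]\to\gr(\U'^\circ v)$ contains some $\fn'_K$. Conversely, consider the objects
\[Q_{r',K}(\W_I)\otimes Q_{r,K}(\pi_\fa)[D'^{-1}]\]
of $\CC'$. By Lemmas \ref{lem:str} and \ref{lem:pbw}, the kernels for their generators are monomial ideals, and these lie in any given $\fn'_{K_0}$ when $K$ is large. Therefore $\gr\A'=\widehat S'_{Z'}$.

Similarly, the topology induced on $S[f_e^{-1}]$ by $\gr\A$ is at most as fine as that defined by the $\fn_K$. By Proposition \ref{prop:real}, $\varphi$ gives a continuous filtered map $\A\to\A'^{\Gamma_0}$, and the composite $S[f_e^{-1}]\to\gr\A\to\gr\A'$ is the map of Lemma \ref{lem:etale}. So the two topologies coincide, and $\gr\A=\widehat S_Z\to(\gr\A')^{\Gamma_0}$ is a topological isomorphism. By completeness, $F_s\A\to(F_s\A')^{\Gamma_0}$ is bijective.

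Call a subspace of $F_s\A$ weakly open if it is open for the topology of $\A'$. Let $O\subset F_s\A$ be an open subspace. It contains some $F_{s'}\A$, and we show by induction on $s-s'$ that it is weakly open. By induction, there is a weakly open $O'$ with $O'\cap F_{<s}\A\subset O$. The subspace $(O\cap O')+F_{<s}\A$ is weakly open, by the result for $\gr_s$. Its intersection with $O'$ is contained in $O$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equiv}]
Put $\epsilon=\sum_{\gamma\in\Gamma_0}\gamma$. Since $\Gamma_0$ acts freely on $Z'$, the element $\epsilon$ generates the unit ideal of $\C[Z']\rtimes\Gamma_0$. The kernel of $F_0\A'\to\C[Z']$ acts nilpotently on each space $F_0\A'v$. Summing a geometric series, we find $a_i,c_i\in F_0\A'$ with $\sum a_i\epsilon c_i=1$ in $\A'\rtimes\Gamma_0$.

Thus $\A'\rtimes\Gamma_0$ is Morita equivalent to $\A'^{\Gamma_0}=\A$, through the functors $M\mapsto M^{\Gamma_0}$ and $M\mapsto\A'\otimes_\A M$. The first functor preserves continuity. For the second, we have
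\[x(y\otimes v)=\sum_ia_i\otimes\Big(\sum_{\gamma\in\Gamma_0}\gamma(c_ixy)\Big)v ,\]
which is continuous in $x\in F_s\A'$ by Lemma \ref{lem:iso}.
\end{proof}

\begin{remark}
Let $\g=\mathfrak{sl}_p$ and let $r$ have denominator $p$. There is one stratum, $I$ is empty, $w$ is a $p$-cycle, and $\Gamma_0=\langle w\rangle$. The $w$-twisted Heisenberg algebra is the Heisenberg ideal of the gap-$p$ Virasoro algebra. So its Whittaker modules with top index $r$, used in \cite{XCT}, carry an action of $\W^k(\mathfrak{sl}_p)$ at every noncritical level.
\end{remark}

\section{Irreducible restricted $\W$-modules}

Let $J\subset\Pi$ and $\theta\in N_J$. Let $\Gamma\subset N_J$ be a subgroup centralizing $\theta$, and let $\D$ be an algebra of countable dimension on which $\Gamma$ acts. We write $\M=\M(J,\theta,\Gamma,\D)$ for the category of restricted $\theta$-twisted $\W_J$-modules with a commuting action of $\D$ and an action of $\Gamma$ compatible with both. The restricted $\W$-modules form $\M(\Pi,1,1,\C)$.

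\subsection{Modules of depth zero}
The difficulty here is that $L_0$ is not assumed to be locally finite.

Let $\U_n$ be the span of the products of modes of total index $n$. The module $Q_{0,0}$ is graded by level. Its level zero is a quotient algebra $\ZZ=\ZZ_J$ of $\U_0$, which acts on every $\Omega_0(M)$. On the top of the twisted Fock module $\pi_\lambda$, $\lambda\in\h_J^\theta$, the mode $x^i_0$ acts as $P_i(\lambda)$ plus terms of lower degree. So by Lemma \ref{lem:pbw}, $\ZZ$ is the polynomial ring in the allowed modes $x^i_0$, and $\h_J^\theta\to\Spec\ZZ$ is finite and surjective.

For a $\ZZ$-module $E$, put $\Delta(E)=Q_{0,0}\otimes_\ZZ E$. Let $\FF$ be an algebraically closed extension of $\C$. An $\FF$-point $\chi$ of $\Spec\ZZ$ gives a Verma module $\Delta(\chi)$ over $\FF$, with irreducible quotient $L(\chi)$.

\begin{lemma}\label{lem:chain}
Let $\chi_0,\chi_1,\dots$ be $\FF$-points such that $L(\chi_{j+1})$ is a subquotient of $\Delta(\chi_j)$ for all $j$. Then there are $I\subset J$ and lifts $\lambda_j\in\h_J^\theta\otimes\FF$ of the $\chi_j$, whose components in $\h_I$ are defined over $\C$ and whose components in $\h_I^\perp$ are all equal.
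\end{lemma}
\begin{proof}
Let $I\subset J$ be $\theta$-stable and $\fa=\h_J\cap\h_I^\perp$. Let $\Delta_I(\lambda)$ be the Verma module over $\W_I\otimes\pi_\fa$ with the same highest weight as $\pi_\lambda$. On level $n$, the natural map $\Delta_J(\lambda)\to\Delta_I(\lambda)$ has a square matrix $A_{JI}(\lambda)$ in the monomial bases. Likewise, the ordered monomials in the positive modes of $\W_J$, viewed as maps from level $n$ to level $0$, are expressed through those of $\W_I\otimes\pi_\fa$ by a square matrix $A'_{JI}(\lambda)$. Both matrices are polynomial in $\lambda$.

On $\pi_\lambda$, a nonzero mode $x^i_m$ equals $dP_i(\lambda)_m$ plus terms of lower degree in $\lambda$. Hence the leading forms of $\det A_{J\emptyset}$ and $\det A'_{J\emptyset}$ are products of Jacobians of $P$ on the eigenspaces of $\theta$. The same holds for $I$, with the same exponents. Dividing, we see that the leading forms of $\det A_{JI}$ and $\det A'_{JI}$ divide a power of $\prod_{\beta\in\Phi_J\setminus\Phi_I}\beta$. If these determinants are nonzero at $\lambda$ for all $n$, then
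\begin{equation}\label{eq:same}
\Delta_J(\lambda)\cong\Delta_I(\lambda),\text{ and the two have the same irreducible quotient.}
\end{equation}

We now use induction on $|J|$. If $\chi_0$ is defined over $\C$, then so are all the $\chi_j$, and we take $I=J$. Otherwise, choose a valuation ring $\mathcal O\supset\C$ of $\FF$, with maximal ideal $\mathfrak m$ and residue field $\C$, which omits some coordinate of $\chi_0$. Choose $\hbar\in\mathfrak m$ so that the elements $\hbar^{d_i}\chi_0(x^i_0)$ lie in $\mathcal O$ and reduce to a nonzero point of $\fc_J^\theta$.

Let $\bar\lambda\in\h_J$ be the preimage of this point which is dominant for the lexicographic order on $\C$. It is $\theta$-fixed, and the roots vanishing on it form $\Phi_I$ for some $\theta$-stable $I\subsetneq J$. The homogenization $\h_J^\theta\times\mathbb A^1\to\fc_J^\theta\times\mathbb A^1$ of the map $\h_J^\theta\to\Spec\ZZ$ is finite and flat. So $\chi_0$ has a lift $\lambda$ with $\hbar\lambda\equiv\bar\lambda$ modulo $\mathfrak m$. Every $\lambda$ satisfying this congruence satisfies \eqref{eq:same}.

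The highest weights of the composition factors of $\Delta_I(\lambda)$ have the same $\fa$-component as $\lambda$. Their lifts again satisfy the congruence. To see this, let $y$ be a generator of $\W_I$ of weight $d$. On each level, $y_0$ has the same characteristic polynomial on $\Delta_I(\lambda)$ as on $\pi_\lambda$, since these modules are generically isomorphic. On $\pi_\lambda$ its matrix has degree at most $d$ in the $\h_I$-component of $\lambda$. So the eigenvalues of $\hbar^dy_0$ lie in $\mathfrak m$, as required.

By \eqref{eq:same}, the sequence $\chi_j$ therefore comes from a sequence of the same kind for $\W_I$ together with a fixed $\fa$-component. The induction hypothesis finishes the proof.
\end{proof}

\begin{lemma}\label{lem:ann}
Let $\fp$ be a prime ideal of $\ZZ$, let $\gamma\in\Gamma$, and let $n>0$. The annihilator in $\U_0$ of level $n$ of $\Delta(\ZZ/\fp)$ is not contained in the preimage of $\gamma\fp$.
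\end{lemma}
\begin{proof}
Suppose that it is. Let $\FF$ be an algebraic closure of the fraction field of $\ZZ/\fp$, and let $\chi_0$ be an $\FF$-point with kernel $\fp$. Level $n$ of $\Delta(\chi_0)$ has a finite filtration whose quotients are levels $L(\chi)_{n'}$ of composition factors. These are irreducible over $\U_0\otimes\FF$, so their annihilators in $\U_0$ are prime. One of them, say $\mathfrak q$, is contained in the preimage of $\gamma\fp$.

The prime ring $\U_0/\mathfrak q$ is a subquotient of a matrix algebra over $\ZZ/\fp$. So it is a PI ring of Gelfand--Kirillov dimension at most $\dim\ZZ/\fp$. A proper quotient of a prime PI ring of finite dimension has smaller dimension \cite[Proposition 3.15]{KL}. Hence $\U_0/\mathfrak q=\ZZ/\gamma\fp$. Since $\U_{-n'}\U_{n'}$ does not kill $L(\chi)_{n'}$, we must have $n'=0$.

Thus $\Delta(\chi_0)$ has a subquotient $L(\chi_1)$ starting at level $n$, with $\ker\chi_1=\gamma\fp$. Repeating the argument, we obtain a sequence as in Lemma \ref{lem:chain} with
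\[\ker\chi_j=\gamma^j\fp,\qquad\chi_j(L_0)=\chi_0(L_0)+jn .\]
Only finitely many primes of $\C[\h_J^\theta]$ lie over the $\gamma^j\fp$. So two lifts $\lambda_j,\lambda_{j'}$ with $j\ne j'$ have the same kernel. Their $\h_I$-components are defined over $\C$, and therefore agree. Then $\lambda_j=\lambda_{j'}$, a contradiction.
\end{proof}

Let $E$ be an irreducible $(\ZZ\otimes\D)\rtimes\Gamma$-module. The central element $L_0$ acts on it by a scalar. So $\Delta(E)$ has a unique irreducible quotient $L(E)$ in $\M$, and $E$ is its lowest $L_0$-eigenspace.

\begin{proposition}\label{prop:zero}
The map $E\mapsto L(E)$ is a bijection onto the irreducible objects of $\M$ of depth zero.
\end{proposition}
\begin{proof}
Let $M$ be such an object. Let $\fp$ be maximal among the annihilators in $\ZZ$ of nonzero vectors of $\Omega_0(M)$; it is prime. Let $E\subset\Omega_0(M)$ be the subspace killed by $\bigcap_\gamma\gamma\fp$. It is a $(\ZZ\otimes\D)\rtimes\Gamma$-module, and each of its nonzero $\ZZ$-submodules contains a vector whose annihilator is some $\gamma\fp$.

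Put $M_+=\sum_{n>0}\U_{-n}E$. Each vector of $M_+$ is killed by a finite product of annihilators of positive levels of the modules $\Delta(\ZZ/\gamma\fp)$. So $E\cap M_+=0$ by Lemma \ref{lem:ann}. If $E'\subset E$ is a nonzero submodule, then $M=\U E'\subset E'+M_+$, whence $E'=E$. Thus $E$ is irreducible and $M=L(E)$.
\end{proof}

\subsection{Modules of positive depth}
Fix $r>0$ and a stratum $Z$, with the notation of Section \ref{ss:strata}. Put
\[\Gamma'=\{u\in W_J\Gamma\cap N_I\mid uw=wu\}.\]
By the uniqueness of $w$, the quotient $\Gamma'/\Gamma_0$ is the stabilizer of $Z$ in $\Gamma$.

Let $\D_Z$ be the algebra generated by $D'^{-1}$ and the $w$-twisted modes $b_n$ with $b\in\fa$ and $|n|\le r$. Let $\mathcal F$ be the Fock space of the modes with $|n|>r$. For an object $M'$ of $\M'=\M(I,w,\Gamma',\D\otimes\D_Z)$ lying in $\CC_{r'}$ for some $r'<r$, the module $M'\otimes\mathcal F$ belongs to $\CC'$. Define
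\[\RR(M')=\Ind_{\Gamma'/\Gamma_0}^{\Gamma}(M'\otimes\mathcal F)^{\Gamma_0}\in\M .\]

\begin{proposition}\label{prop:step}
{\rm(1)} The functor $\RR$ is an equivalence onto the category of objects of $\M$ which lie in $\CC_r$, are supported in $\Gamma\overline Z$, and have $D$ invertible.

{\rm(2)} Let $M\in\M$ be irreducible of positive depth. There are a unique $r$ and a unique $\Gamma$-orbit of strata $Z$ such that $M$ embeds in an object of this category. Moreover, $M[D^{-1}]=\RR(M')$ for a unique irreducible $M'$, and $M'$ has depth less than $r$.
\end{proposition}
\begin{proof}
By the Stone--von Neumann theorem \cite[Theorem 1.7.3]{FLM} and Lemma \ref{lem:loc}(3), every object of $\CC'$ is canonically of the form $M'\otimes\mathcal F$. The equivalence of Theorem \ref{thm:equiv} transports the actions of $\D$ and $\Gamma'$, since $\varphi$ is $\Lambda$-equivariant.

Now take a module in $\CC_r$ on which $D_e$ is invertible and the $D_j$, $j>e$, are locally nilpotent. Choose a function in $\C[\fc_J^r][f_e^{-1}]$ taking distinct constant values on the strata with this $e$. By Lemma \ref{lem:loc}(1), the generalized eigenspaces of a lift of this function split the module into summands lying in the categories $\CC_Z$. The group $\Gamma$ permutes these summands. This proves (1).

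For (2), let $r$ be the depth of $M$. Then $M\in\CC_r$, and $\Supp M\not\subset\{0\}$ by Lemma \ref{lem:loc}(3). Let $e\geq 1$ be the largest index such that $D_e$ is not locally nilpotent. Since $D_e$ commutes with $\D$ and $\Gamma$, it is injective on $M$. Every nonzero submodule of $M[D_e^{-1}]$ meets $M$, so $M[D_e^{-1}]$ has no proper nonzero submodule stable under $D_e^{-1}$. Hence only one orbit of strata occurs, and (1) gives $M'$.

The number $r$ is unique because $D$ kills $\Omega_{r'}(M)$ for $r'<r$. The index $e$, the orbit and $M'$ are then determined by $M$.
\end{proof}

\subsection{Structure of irreducible restricted modules}
An \textbf{irregular type} is a finite sum $\lambda(z)=\sum_{n\in\Q_{>0}}\lambda_nz^{-n}$ with $\lambda_n\in\h$.

\begin{definition}
A \textbf{datum} $\tau$ consists of a function $\nu:\Phi\to\Q_{\ge0}$ and a coset $W_0w$ of the Weyl group $W_0$ of $\nu^{-1}(0)$, such that the set of irregular types
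\[B_\tau=\{\lambda\mid\lambda(e^{2\pi i}z)=w\lambda(z),\ \beta(\lambda)\text{ has a pole of order }\nu(\beta)\text{ for all }\beta\in\Phi\}\]
is nonempty. Here order $0$ means $\beta(\lambda)=0$.
\end{definition}

The set $B_\tau$ is the complement of finitely many hyperplanes in a finite dimensional vector space. Let $r_1>\dots>r_m$ be the positive values of $\nu$. After conjugating $\tau$, we may assume that
\[\{\beta\mid\nu(\beta)<r_j\}=\Phi_{I_j},\qquad\Pi=I_0\supsetneq I_1\supsetneq\dots\supsetneq I_m=I,\qquad wI=I .\]
Let $\ZZ_I$ be the algebra of the previous subsections for the twist $w$, and put
\begin{gather*}
\Gamma_\tau=\{u\in N_I\mid u\nu=\nu,\ uw=wu\},\qquad\ZZ_\tau=\ZZ_I\otimes\C[(\h_I^\perp)^w],\\
\D_\tau=(\Diff(B_\tau)\otimes\ZZ_\tau)\rtimes\Gamma_\tau .
\end{gather*}
Here $\Diff$ denotes algebraic differential operators, and $\ZZ_\tau$ is a polynomial ring in $\dim\h^w$ variables. The group $\Gamma_\tau$ acts freely on $B_\tau$, because the stabilizer in $W$ of a point of $B_\tau$ is $W_I$.

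The data record the successive choices in Proposition \ref{prop:step}. To see this, let $w_j$ be the element of $W_{I_j}w\cap N_{I_j}$. Let $\tau_j$ be the datum with coset $W_{I_j}w$ obtained by replacing the values of $\nu$ below $r_j$ by $0$, and let $\tau_0$ be the datum with $\nu=0$. The stabilizer of $\tau_j$ in $W$ is $W_{I_j}\Gamma_{\tau_j}$. By Section \ref{ss:strata}, extending $\tau_{j-1}$ to $\tau_j$ up to conjugacy amounts to choosing $r_j$ and a $\Gamma_{\tau_{j-1}}$-orbit of strata for $(I_{j-1},w_{j-1})$. The associated group $\Gamma'$ is $\Gamma_{\tau_j}$.

We fix a representative and a map $\varphi$ for each such choice. This gives one datum $\tau$ in each $W$-conjugacy class, and functors $\RR_1,\dots,\RR_m$.

Put $\fa_j=\h_{I_{j-1}}\cap\h_{I_j}^\perp$. A $w$-equivariant irregular type lies in $B_\tau$ if and only if it has no $\h_I$-component and, for each $j$, its $\fa_j$-component has order $r_j$ with leading coefficient in the $j$-th set $Z'$. So the positive modes in the algebras $\D_Z$ are coordinates on $B_\tau$, the negative modes are the corresponding derivatives, and the zero modes are central. The tensor product of these algebras is therefore $\Diff(B_\tau)\otimes\C[(\h_I^\perp)^w]$.

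For an irreducible $\D_\tau$-module $E$, define the \textbf{standard module}
\[M(\tau,E)=\RR_1\cdots\RR_m\,L(E).\]
It is built from $E$, twisted Fock spaces and irreducible twisted highest weight $\W_I$-modules, by taking invariants and inducing under finite groups.

\begin{theorem}\label{thm:main}
Let $\g$ be a simple Lie algebra and $k\ne-h^\vee$.

{\rm(1)} Each standard module has at most one irreducible submodule.

{\rm(2)} Every irreducible restricted $\W^k(\g)$-module is isomorphic to the irreducible submodule of $M(\tau,E)$ for exactly one conjugacy class of data $\tau$ and one isomorphism class of irreducible $\D_\tau$-modules $E$.

{\rm(3)} If $\C[B_\tau]$ acts locally finitely on $E$, then $M(\tau,E)$ is irreducible. The irreducible modules obtained in this way are in bijection with
\[\bigsqcup_\tau\ (B_\tau\times\Spec\ZZ_\tau)/\Gamma_\tau .\]
\end{theorem}
\begin{proof}
(1) Suppose that any two nonzero subobjects of $M'$ intersect. Let $X,Y$ be nonzero subobjects of $\RR(M')$. By Proposition \ref{prop:step}(1), $X[D^{-1}]$ and $Y[D^{-1}]$ intersect. Multiplying by a power of $D$, we get $X\cap Y\ne0$. By induction, any two nonzero submodules of $M(\tau,E)$ intersect.

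(2) Starting with an irreducible module $M_0$, apply Proposition \ref{prop:step}(2) repeatedly. We obtain irreducible objects $M_j$ with $M_{j-1}\subset\RR_j(M_j)$. The sets $I_j$ decrease strictly, so some $M_m$ has depth zero. By Proposition \ref{prop:zero}, $M_m=L(E)$. Since the functors are exact, $M_0\subset M(\tau,E)$.

Conversely, suppose that $M_0$ embeds in some $M(\tau,E)$. By Proposition \ref{prop:step}, the first step of $\tau$ is the one determined by $M_0$, and $M_1$ embeds in $\RR_2\cdots\RR_mL(E)$. Continuing, we find that $\tau$ and $E$ are those just constructed.

(3) At each step $D'$ acts locally finitely. The symbols of $D$ and $D'$ agree modulo nilpotents, so $D$ is locally finite by Lemma \ref{lem:loc}(1). Hence every subobject is stable under $D^{-1}$, and each $\RR_j$ preserves irreducibility here.

By Kashiwara's lemma, a $\Diff(B_\tau)$-module on which $\C[B_\tau]$ is locally finite is a direct sum of delta modules at points. Since $\Gamma_\tau$ acts freely on $B_\tau$, the irreducible $E$ of this kind correspond to the $\Gamma_\tau$-orbits on $B_\tau\times\Spec\ZZ_\tau$.
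\end{proof}

\begin{remark}
The datum with $\nu=0$ gives the irreducible highest weight modules. The data with $\nu$ constant and positive give the modules of Theorem \ref{thm:reg}(2). For $\mathfrak{sl}_2$ there are no other data, and we recover \cite{MZ}.

A standard module can have zero socle. For $\mathfrak{sl}_2$ and $r=1/2$, the algebra $H_r$ is generated by $L_0$ and $L_1$. Its module $\C[L_1^{\pm1}]$ is irreducible over $H_r[L_1^{-1}]$, but has no irreducible $H_r$-submodule.
\end{remark}

\section{Appendix}

Here we prove Proposition \ref{prop:phi}. The point is that the structure of a $W$-algebra is given by differential operators, and these extend uniquely along \'etale maps.

\subsection{Maps of differential type}
Let $R$ be a polynomial ring contained in a commutative ring $R'$. Call a linear map $R\to R'$ \textbf{differential} if its restriction to the subring generated by any finite set of variables is a differential operator. Equivalently, it is a sum $\sum c_\alpha\partial^\alpha$ of partial derivatives in which any finite set of variables supports only finitely many terms. Bidifferential maps are defined in the same way, and these classes are closed under composition. A filtered map is \textbf{of differential type} if all its homogeneous components for the degree are differential. By Wick's formula, the products in a Heisenberg vertex algebra are of differential type.

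Put $R_I=\gr\W_I=\C[\partial^nP_i]$. Let $\sigma_I:R_I\to\W_I$ send a monomial to the right-nested normally ordered product of the corresponding $\partial^nx^i$, averaged over all orderings. It is an $N_I$-equivariant linear isomorphism. We use these maps to identify $\W_J$ with $R_J$, and $V'$ with $R=R_I\otimes\pi_\fa$. We have inclusions of commutative rings $R_J\subset R\subset\pi_{\h_J}$, on which $\Lambda$ acts compatibly by ring automorphisms.

\begin{lemma}\label{lem:diff}
The products of $V'$ and the vertex algebra embedding $\iota:\W_J\to V'$ are of differential type. The leading component of $\iota$ is the ring inclusion $R_J\subset R$.
\end{lemma}
\begin{proof}
We first show that $\sigma_I:R_I\to\pi_{\h_I}$ is of differential type. The operator $(\partial^nx^i)_{(-1)}$ is multiplication by $\partial^nP_i$, plus differential corrections which lower the degree. Apply a product of such operators to $\mathbf 1$, and take the component in which the degree drops by $j$. It involves at most $j$ corrections. If the variables come from a fixed finite set, these corrections act on polynomials in a fixed finite set of variables, and so have bounded order.

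By the Leibniz rule, this component is a sum over subsets of the factors, of bounded size: those which contribute a correction or are differentiated. Each term is a polynomial depending only on the ordered subset, multiplied by the remaining factors. After averaging over orderings, this is a differential map.

Now let $T$ be a filtered linear or bilinear map into $R$ such that $\sigma T$ is of differential type, where $\sigma=\sigma_I\otimes1$. Its components satisfy
\[T_j=(\sigma T)_j-\sum_{i\ge1}\sigma_iT_{j-i},\]
so $T$ is of differential type by induction. This applies to the products of $V'$, and to $\iota$, for which $\sigma\iota=\sigma_J$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:phi}}
Let $\widehat R$ be the completion of $R[\delta^{-1}]$, in each weight and degree, with respect to the ideal generated by the coordinates of $\fc_I$. Then $\B$ is the completion of $\widehat R$, in each weight, with respect to the degree. Differential maps on $R$ extend uniquely to $\widehat R$, and the products of $\B$ are the extensions of those of $V'$.

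The Jacobian of $q$ is invertible in $\widehat R$, since its square restricts to a nonzero multiple of $\delta$ on $\{0\}\times\fa$. The Jacobian matrix of the variables of $R_J$ with respect to those of $R$ is block triangular, with that of $q$ on the diagonal. So the partial derivatives of $R_J$ extend uniquely to commuting derivations of $\widehat R$, and almost all of them kill any given element. Consequently, a differential or bidifferential map on $R_J$ has exactly one such extension to $\widehat R$.

By Lemma \ref{lem:diff}, $\iota$ extends to a map $\tilde\iota:\B\to\B$ of differential type. Its leading component is the identity, so it is invertible. The products
\[a*_la'=\tilde\iota^{-1}\big((\tilde\iota a)_{(l)}(\tilde\iota a')\big)\]
are of differential type. On $R_J$ they are the products of $\W_J$, which are $\Lambda$-invariant. By uniqueness, they are $\Lambda$-invariant on $\B$. Hence
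\[\rho(u)=\tilde\iota\,u\,\tilde\iota^{-1}\qquad(u\in\Lambda)\]
is a second action of $\Lambda$ on $\B$ preserving the original products, and $\iota$ is equivariant for this action.

Let $G_j$ be the group of linear automorphisms $c$ of $\B$ which preserve the weight, the vacuum and the products, and satisfy $(c-1)F_p\subset F_{p-j}$ for all $p$. If $c\in G_j$ with $j\geq1$, then $\exp(t\log c)\in G_j$ for all $t\in\C$. Indeed, modulo each $F_p$ the required identities are polynomial in $t$, and they hold for $t\in\Z$. So the quotients $G_j/G_{j+1}$ are vector spaces, and $H^1(\Lambda,G_j/G_{j+1})=0$.

The map $u\mapsto\rho(u)u^{-1}$ is a $1$-cocycle with values in $G_1=\varprojlim G_1/G_j$. By successive approximation, there is $c\in G_1$ with $c\rho(u)c^{-1}=u$ for all $u\in\Lambda$. The map $\varphi=c\circ\iota$ has the required properties. \qed

\begin{thebibliography}{BBCCN}
\bibitem[AY]{AY} D. Adamovi\'c, N. Yu, Whittaker modules for the principal $W$-algebra $\mathcal W^k(\mathfrak{sl}_3)$ via free field realizations, arXiv:2611.01428.
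\bibitem[A1]{A1} T. Arakawa, Representation theory of $\mathcal W$-algebras, Invent. Math. 169 (2007).
\bibitem[A2]{A2} T. Arakawa, Introduction to W-algebras and their representation theory, in: Perspectives in Lie Theory, Springer, 2017.
\bibitem[ACL]{ACL} T. Arakawa, T. Creutzig, A. Linshaw, $W$-algebras as coset vertex algebras, Invent. Math. 218 (2019).
\bibitem[AKM]{AKM} T. Arakawa, T. Kuwabara, F. Malikov, Localization of affine W-algebras, Comm. Math. Phys. 335 (2015).
\bibitem[BV]{BV} D. Babbitt, V. Varadarajan, Formal reduction theory of meromorphic differential equations: a group theoretic view, Pacific J. Math. 109 (1983).
\bibitem[BE]{BE} R. Bezrukavnikov, P. Etingof, Parabolic induction and restriction functors for rational Cherednik algebras, Selecta Math. 14 (2009).
\bibitem[BBCCN]{BBCCN} G. Borot, V. Bouchard, N. Chidambaram, T. Creutzig, D. Noshchenko, Higher Airy structures, $\mathcal W$ algebras and topological recursion, Mem. Amer. Math. Soc. 296 (2024).
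\bibitem[FF]{FF} B. Feigin, E. Frenkel, Quantization of the Drinfeld--Sokolov reduction, Phys. Lett. B 246 (1990).
\bibitem[FJK]{FJK} E. Feli\'nska, Z. Jask\'olski, M. Koszto{\l}owicz, Whittaker pairs for the Virasoro algebra and the Gaiotto--Bonelli--Maruyoshi--Tanzini states, J. Math. Phys. 53 (2012).
\bibitem[FB]{FB} E. Frenkel, D. Ben-Zvi, Vertex Algebras and Algebraic Curves, 2nd ed., Amer. Math. Soc., 2004.
\bibitem[FLM]{FLM} I. Frenkel, J. Lepowsky, A. Meurman, Vertex Operator Algebras and the Monster, Academic Press, 1988.
\bibitem[GT]{GT} D. Gaiotto, J. Teschner, Irregular singularities in Liouville theory and Argyres--Douglas type gauge theories, J. High Energy Phys. 12 (2012).
\bibitem[G]{G} N. Genra, Screening operators and parabolic inductions for affine $\mathcal W$-algebras, Adv. Math. 369 (2020).
\bibitem[GKM]{GKM} M. Goresky, R. Kottwitz, R. MacPherson, Codimensions of root valuation strata, Pure Appl. Math. Q. 5 (2009).
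\bibitem[KMST]{KMST} H. Kanno, K. Maruyoshi, S. Shiba, M. Taki, $\mathcal W_3$ irregular states and isolated $\mathcal N=2$ superconformal field theories, J. High Energy Phys. 03 (2013).
\bibitem[K]{K} B. Kostant, The principal three-dimensional subgroup and the Betti numbers of a complex simple Lie group, Amer. J. Math. 81 (1959).
\bibitem[KL]{KL} G. Krause, T. Lenagan, Growth of Algebras and Gelfand--Kirillov Dimension, revised ed., Amer. Math. Soc., 2000.
\bibitem[Lo]{Lo} I. Losev, Quantized symplectic actions and $W$-algebras, J. Amer. Math. Soc. 23 (2010).
\bibitem[LGZ]{LGZ} R. L\"u, X. Guo, K. Zhao, Irreducible modules over the Virasoro algebra, Doc. Math. 16 (2011).
\bibitem[MO]{MO} D. Maulik, A. Okounkov, Quantum groups and quantum cohomology, Ast\'erisque 408 (2019).
\bibitem[MZ]{MZ} V. Mazorchuk, K. Zhao, Simple Virasoro modules which are locally finite over a positive part, Selecta Math. 20 (2014).
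\bibitem[MP]{MP} A. Moy, G. Prasad, Unrefined minimal $K$-types for $p$-adic groups, Invent. Math. 116 (1994).
\bibitem[OW]{OW} M. Ondrus, E. Wiesner, Whittaker modules for the Virasoro algebra, J. Algebra Appl. 8 (2009).
\bibitem[R]{R} S. Raskin, $\mathcal W$-algebras and Whittaker categories, Selecta Math. 27 (2021).
\bibitem[TYZ]{TYZ} H. Tan, Y. Yao, K. Zhao, Simple restricted modules over the Heisenberg--Virasoro algebra as VOA modules, arXiv:2110.05714.
\bibitem[XCT]{XCT} C. Xu, F. Chen, S. Tan, Non-weight modules over gap-$p$ Virasoro algebras, arXiv preprint, 2025.
\end{thebibliography}
\end{document}
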